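\documentclass[reqno]{amsart}

\usepackage[hmargin=30mm,vmargin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
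\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Rational Equivalence of Special and CM Points]{Rational Equivalence of Special and CM Points on Unitary and Orthogonal Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bruinier, Rosu, and Zemel proved that the generating series of corrected special 0-cycles on a toroidal compactification is modular. We determine this series. On a unitary Shimura variety of dimension at least 3, the Albanese map is injective on the degree 0 cycles supported on special points, and the series is a combination of cuspidal theta series. On an orthogonal Shimura variety of dimension $n$, the class of a CM point whose CM field has degree less than $\frac{n}{4}$ depends only on the maximal real subfield, and it is the class of a cusp if this degree is at most 18.
\end{abstract}

\maketitle

\section{Introduction}

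\subsection{Special 0-Cycles and the Beilinson--Bloch Conjecture}

By the work of Kudla and Millson \cite{KM}, the generating series of special cycles on an orthogonal or unitary Shimura variety $X$ is modular in cohomology. Kudla asked in \cite{Ku2} for the same statement in the Chow groups of $X$ and of a toroidal compactification $X^{\tor}$. On $X$ it was obtained in \cite{Bo}, \cite{Zh}, and \cite{BR} for orthogonal groups over $\QQ$. For unitary groups Liu reduced it in \cite{Li1} to a convergence statement, which Raum has now proved over every CM field in \cite{Ra}. On $X^{\tor}$, divisors are treated in \cite{BZ} and \cite{BHKRY}, and Greer and Tayou \cite{GT} treat the unitary case in cohomology up to the middle codimension.

In codimension $n=\dim X$, Bruinier, Rosu, and Zemel \cite{BRZ} subtract from each special 0-cycle a multiple of a boundary point $s$, and prove the modularity of
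\[
F^{\circ}=\sum_{T,\underline{\mu}}\big(Z(T,\underline{\mu})-\deg Z(T,\underline{\mu})\cdot[s]\big)q^{T}\mathfrak{e}_{\underline{\mu}}.
\]
In the unitary case they need a restriction on the field or a convergence hypothesis, both of which \cite{Ra} removes. Which modular form $F^{\circ}$ is was left open. It should be governed by the following conjecture of Beilinson and Bloch.

\begin{conj} \label{BB}
On a smooth projective variety over $\overline{\QQ}$, the Albanese map is injective on the Chow group of 0-cycles of degree 0.
\end{conj}

Accordingly, \cite{BRZ} expects $F^{\circ}$ to vanish in the orthogonal case for large $n$ but not in the unitary case, and suggests using modularity to attack this consequence of the conjecture. The closest results in that direction that we know of concern boundary points (Ma \cite{Ma}) and Faber--Pandharipande cycles of Shimura curves (Qiu \cite{Q}). We carry out this suggestion, for individual points rather than weighted sums.

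\subsection{The Results}

Let $E$ be a CM field with maximal real subfield $k$. Let $V$ be a Hermitian space over $E$ of signature $(n,1)$ at one real place of $k$ and $(n+1,0)$ at the others, and let $X=\Gamma\backslash\D$ be the ball quotient for a neat congruence subgroup $\Gamma$. We write $X^{\tor}$ for its smooth toroidal compactification, which is $X$ itself if $X$ is compact. A \emph{special point} is the image of a negative line that is defined over $E$. A \emph{special boundary point} is a cusp of a special curve. The special boundary points define a single class $[s]\in\CH^{n}(X^{\tor})_{\QQ}$ by Theorem 1.2 of \cite{Ma}. As Ma observes, this fails for arbitrary boundary points, so in the unitary case we always take $s$ to be special.

\begin{thm} \label{main}
If $n\geq3$, then the Albanese map is injective on the degree 0 part of the subgroup of $\CH^{n}(X^{\tor})$ generated by the special points and the special boundary points.
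\end{thm}

For $k=\QQ$, the setting of \cite{BRZ}, we obtain the following description of the series.

\begin{thm} \label{series}
Let $E$ be any imaginary quadratic field and let $n\geq2$. Then $F^{\circ}$ is a cusp form, and it is non-zero for a suitable lattice in $V$ and a suitable $\Gamma$. If $n\geq3$, then $F^{\circ}$ is determined by its image in $\Alb(X^{\tor})\otimes\CC$. Its components are then linear combinations of theta series
\[
\sum_{x \in W^{n}}\varphi(x)\det(x)q^{Q(x)}\qquad\text{and}\qquad\sum_{x \in W^{n}}\varphi(x)\overline{\det(x)}q^{Q(x)}
\]
of positive definite Hermitian spaces $W$ of dimension $n$, with $\varphi$ a Schwartz function on $W^{n}\otimes\A_{f}$.
\end{thm}

Now let $V$ be a quadratic space of signature $(n,2)$ over $\QQ$, let $X=\Gamma\backslash\D$ for a neat congruence subgroup, and let $X^{\tor}$ be smooth and projective. For a CM point $z\in\D$, the smallest subspace $T_{z} \subseteq V$ whose complexification contains $z$ is a Hermitian line over a CM field $E_{z}\subseteq\CC$. The special points are those with $[E_{z}:\QQ]=2$. Our result also covers CM points that do not appear in Kudla's series.

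\begin{thm} \label{orth}
Let $z$ be a CM point with $4[E_{z}:\QQ]<n$. Then the class of $z$ in $\CH^{n}(X^{\tor})$ depends only on the field $E_{z}\cap\RR$. It equals $[s]$ if this field is obtained from a field of degree at most 9 by successive quadratic extensions. In particular $F^{\circ}=0$ for $n\geq9$.
\end{thm}

For example, on a moduli space of polarized K3 surfaces of any degree and any neat congruence level, all CM points of Picard rank at least 18 are rationally equivalent.

We do not obtain Theorem \ref{main} for $n=2$. In that case we only show that a special 0-cycle in the Albanese kernel vanishes rationally if it is a Hecke eigenvector with automorphic eigenvalues (see Section \ref{conclusion}). Nor do we know whether the class in Theorem \ref{orth} is $[s]$ for every field.

The proof starts from the fact that $F^{\circ}$ transforms like a theta series of an \emph{incoherent} space in the sense of Kudla and Rallis \cite{KR}, so that its standard $L$-function cannot have a certain pole. For $n\geq4$ this leaves only the Hecke eigenvalues of the Albanese variety, and we conclude by proving a multiplicity one statement. For $n=3$ modularity allows a further family of eigenvalues. We exclude it by intersecting special curves with line bundles in $\Pic^{0}$, which leads to modular forms on $\UU(2,1)$. Their cohomological counterparts appear in the work of Bergeron, Millson, and M{\oe}glin \cite{BMM}.

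We use Mok's classification \cite{Mok} for quasi-split unitary groups. The inputs that were outstanding in that work are supplied by the preprints \cite{AGIKMS} and \cite{HD}.

\subsection{Structure of the Paper}

Section \ref{Theta} collects the results on theta lifts that we use, and Section \ref{Shim} sets up the generating series, whose cuspidality is proved in Section \ref{Cusp}. Sections \ref{Unit} and \ref{Orth} treat the unitary and the orthogonal case. Appendix \ref{Conv} contains a convergence theorem for $\UU(2,1)$, and Appendix \ref{NonVan} proves the non-vanishing of $F^{\circ}$.

\section{Weil Representations and Theta Lifts \label{Theta}}

Let $\A$ be the ad\`{e}les of $k$, let $\varepsilon$ be the quadratic character of $E/k$, and write $[H]=H(k) \backslash H(\A)$. For a representation $\pi$ of an ad\`{e}lic unitary group, $\psi(\pi)$ denotes the Satake parameters of its standard base change at almost all places. We call $\psi(\pi)$ \emph{automorphic} if it belongs to an isobaric automorphic representation of a general linear group over $E$. We set $\tau[r]=\tau|\cdot|^{(r-1)/2}\boxplus\dots\boxplus\tau|\cdot|^{(1-r)/2}$.

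Let $A$ and $B$ be a Hermitian and a skew-Hermitian space, in either order, of dimensions $p$ and $q$. A Hecke character $\chi$ of $E$ with $\chi|_{\A^{\times}}=\varepsilon^{q}$ defines a Weil representation $\omega_{A}^{B,\chi}$ of $\UU(A)$, which is multiplicative for orthogonal sums in $A$. A local irreducible representation \emph{comes from} $(B,\chi)$ if it is a quotient of $\omega_{A}^{B,\chi}$. A cuspidal representation comes \emph{globally} from $(B,\chi)$ if it is not orthogonal to the associated theta functions. We use the following results.

\begin{enumerate}[(T1)]
\item \emph{Howe duality} (\cite{MVW}, \cite{GaT}, \cite{Mi}). At a finite place, the maximal $\pi$-isotypic quotient of $\omega_{A}^{B,\chi}$ is $\pi\boxtimes\Theta(\pi)$, with $\Theta(\pi)$ of finite length. If $\Theta(\pi)\neq0$, it has a unique irreducible quotient $\theta(\pi)$, and this determines $\pi$. For unramified data, the spherical vectors for one group are generated under the other by the standard vector, and $\pi$ is unramified if and only if $\theta(\pi)$ is. For $p \geq q$ the spherical Hecke algebras then correspond according to $\psi(\pi)=\chi\otimes(\psi(\theta(\pi)^{\vee})\boxplus1[p-q])$, up to a fixed twist of $\theta(\pi)$. There is no twist when $\UU(B)$ acts linearly in a Schr\"{o}dinger model.
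\item \emph{Conservation} (\cite{SZ}). At a non-split place, finite or real, suppose that $\pi$ comes from both $(B,\chi)$ and $(B',\chi)$ with $\dim B+\dim B'\leq2p$. Then $B$ and $B'$ have the same Witt class.
\item \emph{Poles} (\cite{Ya}, and Theorem B.4 of \cite{Li2}). Let $\pi$ be cuspidal, let $\chi$ be conjugate self-dual, and let $0 \leq q<p$. If $L^{S}(s,\pi\times\chi^{-1})$ has a pole at $s=\frac{p-q+1}{2}$, then $\chi|_{\A^{\times}}=\varepsilon^{q}$ and $\pi$ comes globally from some $(B,\chi)$ with $\dim B=q$.
\item \emph{Central values} (\cite{GQT}, \cite{Ya}). Let $A$ be totally definite and let $\pi$ be cuspidal and tempered. If $L(\frac{1}{2},\pi\times\chi^{-1})\neq0$ and $\chi|_{\A^{\times}}=\varepsilon^{p}$, then $\pi$ comes globally from some $(B,\chi)$ with $\dim B=p$. For $p=1$ the converse holds.
\item \emph{Base change} (\cite{Mok}, and \cite{Rog} in at most 3 variables). For a cuspidal $\pi$ on a quasi-split unitary group, or on one in at most 3 variables, we have $\psi(\pi)=\boxplus_{i}\tau_{i}[r_{i}]$ with $\tau_{i}$ unitary, cuspidal, and conjugate self-dual.
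\end{enumerate}

We also use the theorems of Jacquet and Shalika \cite{JS}. An isobaric representation is determined by almost all of its Satake parameters. For unitary cuspidal $\tau$, these parameters have absolute values strictly between $q_{v}^{-1/2}$ and $q_{v}^{1/2}$, and $L^{S}(s,\tau)$ has no zero with $\operatorname{Re}s\geq1$.

\begin{lem} \label{Mackey}
Let $\beta_{1},\beta_{2}$ be characters of a $p$-adic field, and let $I$ be the representation of $\GL_{2m}$ obtained by normalized induction from $(\beta_{1}\circ\det_{m})\boxtimes(\beta_{2}\circ\det_{m})$.
\begin{enumerate}[(i)]
\item Under $\GL_{m}\times\GL_{m}$, the space $I$ contains $C_{c}^{\infty}(\GL_{m})$, with the second factor twisted by $\beta_{1}\beta_{2}\circ\det$. Under the first factor, every irreducible subquotient of $I/C_{c}^{\infty}(\GL_{m})$ has $\beta_{1}|\cdot|^{1/2}$ or $\beta_{2}|\cdot|^{-1/2}$ in its cuspidal support.
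\item If $m=2$ and $\rho\boxtimes\gamma$ is an irreducible quotient of $I$ under $\GL_{3}\times\GL_{1}$, then $\rho$ has cuspidal support $\{\beta_{1},\beta_{2},\beta_{1}\beta_{2}\gamma^{-1}\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter $I$ by the orbits on the Grassmannian. In (i), an orbit consists of the $m$-planes meeting the two summands in dimensions $t_{1}$ and $t_{2}$. Under the first factor, its contribution is induced from $\GL_{t_{1}}\times\GL_{m-t_{1}-t_{2}}\times\GL_{t_{2}}$, where the outer blocks act by $\beta_{1}|\det|^{t_{1}/2}$ and $\beta_{2}|\det|^{-t_{2}/2}$. In (ii), the open orbit gives quotients of $\beta_{1}\times\beta_{1}\beta_{2}\gamma^{-1}\times\beta_{2}$. The closed orbits give $\beta_{1}|\det_{2}|^{1/2}\times\beta_{2}$ with $\gamma=\beta_{2}|\cdot|^{-1}$, and $\beta_{1}\times\beta_{2}|\det_{2}|^{-1/2}$ with $\gamma=\beta_{1}|\cdot|$. The lemma follows.
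\end{proof}

\section{Unitary Shimura Varieties and their Special Points \label{Shim}}

\subsection{Functionals on 0-Cycles}

Let $G=\UU(V)$ and $\Sh_{K}(V)=G(k)\backslash\D \times G(\A_{f})/K$ for neat $K$. Chow groups, Picard groups, and cohomology always refer to the toroidal compactification. Let $\Lambda(V)$ be the union over all $K$ of the spaces $\Hom(\CH_{0}(\Sh_{K}(V)^{\tor}),\CC)$, with transition maps dual to pushforward. This is a smooth representation of $G(\A_{f})$, and we view its elements as functions $\lambda(z,g)$ on $\D \times G(\A_{f})$.

Let $\LL$ be the tautological bundle, which is rationally trivial on the boundary. For a connected special subvariety $Y$ of dimension $m\geq1$, let $\xi_{Y}$ be the multiple of $\LL^{m}\cdot\overline{Y}$ that has degree 1. On a component $X$ of $\Sh_{K}(V)$ we define the \emph{base class} $o$ to be $\xi_{X}$ if $X$ is compact, and $[s]$ otherwise. On a non-compact curve these two classes agree, by the Manin--Drinfeld theorem.

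Let $\Lambda^{0}(V)$ consist of the functionals that kill $o$ on each component, and let $\Lambda_{\Alb}(V)\subseteq\Lambda^{0}(V)$ consist of those that also kill the Albanese kernel. The Hecke action on $\Lambda_{\Alb}(V)$ factors through that on $H^{1}$. Hence $\Lambda_{\Alb}(V)$ is a sum of irreducible constituents of $H^{1}(V):=\varinjlim H^{1}(\Sh_{K}(V)^{\tor},\CC)$. For $n=1$ we have $\Lambda_{\Alb}(V)=\Lambda^{0}(V)$.

For a negative $E$-line $z \subseteq V$ and $\lambda\in\Lambda^{0}(V)$ we put
\[
\lambda^{\natural}(z,g)=\int_{\UU(z)(k)\backslash\UU(z)(\A_{f})}\lambda(z,tg)\,dt.
\]
This is the value of $\lambda$ on the average of the classes $[z,tg]-o$. Let $M_{K}$ be the complex span of these averages in the Chow group.

\subsection{Theta Classes}

Let $\fa$ be a skew-Hermitian line and let $\chi|_{\A^{\times}}=\varepsilon$. At a real place write $\chi(t)=(t/|t|)^{m}$. For a positive line $\ell$, the Fock model of $\omega_{\ell}^{\fa,\chi}$ has the weight $e(j+\frac{1}{2})+\frac{m}{2}$ in degree $j\geq0$, where $e=\pm1$ is the sign of $\fa$. For a negative line, $e$ is replaced by $-e$. We call $(\fa,\chi)$ \emph{admissible} if $m=-e$ at all real places. For a totally positive space $U$, this says that the vacuum vector is invariant under $\UU(U)(k_{\infty})$. It then defines a theta functional $\Theta_{U}$ on $\omega_{U,f}^{\fa,\chi}$.

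For an admissible pair, the vectors of degree 1 in the positive variables at the indefinite place give holomorphic or antiholomorphic 1-forms on $\Sh_{K}(V)$. This is the construction of Kazhdan \cite{Ka} and Shimura \cite{Sh1}. The forms extend to the compactification, by \cite{MR} if $n\geq2$ and by cuspidality if $n=1$. We obtain equivariant maps $\theta_{V}:\omega_{V,f}^{\fa,\chi} \to H^{1}(V)$, whose values we call \emph{theta classes}. For $V=V' \oplus U$ with $U$ totally positive and $\dim V'\geq2$, they satisfy
\begin{equation} \label{restr}
\theta_{V}(\phi'\otimes\phi_{U})|_{\Sh(V')}=\Theta_{U}(\phi_{U})\,\theta_{V'}(\phi').
\end{equation}

The complexified isogeny category of abelian varieties is semisimple, and $H^{1}$ is faithful on it. It follows that each Hecke-isotypic part of $\Lambda_{\Alb}$, or of $\Pic^{0}\otimes\CC$, is spanned by the images of the corresponding part of $H^{1}$ under natural transformations $\eta$ of functors of the Albanese variety. These commute with pullbacks, so \eqref{restr} also holds for $\eta\theta_{V}$.

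\begin{lem} \label{endo}
Let $n=1$, and let $\rho$ be a cuspidal representation contributing to $H^{1}(V)$ with $\psi(\rho)=\chi_{1}\boxplus\chi_{2}$, for conjugate self-dual characters $\chi_{i}$. Then the $\rho_{f}$-part of $H^{1}(V)$ is spanned by theta classes of admissible pairs $(\fa,\chi_{i})$.
\end{lem}

\begin{proof}
Passing to an orthogonal complement, it suffices to show that every such $\rho$ pairs non-trivially with one of these classes. By (T3), $\rho$ comes globally from some $(\fa_{i},\chi_{i})$ for both $i=1,2$. At a definite place, only the vacuum with $m=-e$ gives the trivial representation.

At the indefinite place, the lowest type of a discrete series of weight 2 occurs in two ways. It has degree 1 in the positive variable and $m=-e$, or degree 1 in the negative variable and $m=e$. In both cases $e$ is the same, being determined by whether $\rho$ is holomorphic. As the central character is trivial at infinity, $m_{1}=-m_{2}$. So the first case occurs for one value of $i$, as required.
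\end{proof}

\subsection{The Generating Series}

Let $\VV$ be the ad\`{e}lic Hermitian space that is positive definite at infinity and has finite part $V_{f}$. It is \emph{incoherent}, that is, it does not come from a space over $E$. Fix $\chi_{V}$ with $\chi_{V}|_{\A^{\times}}=\varepsilon^{n+1}$, and let $G_{r}=\UU(r,r)$ act on the Schwartz space $S(\VV^{r})$ with this splitting.

For $\lambda\in\Lambda^{0}(V)^{K}$ and $\varphi \in S(V_{f}^{n})^{K}$, let $Z_{\lambda}(\varphi)=\operatorname{vol}(K)\sum_{T}\lambda(Z(T,\varphi))q^{T}$. Here $Z(T,\varphi)$ is Kudla's weighted cycle, whose components $Y$ of positive dimension are replaced by $(\LL^{\vee})^{\dim Y}\cdot\overline{Y}$. The series is independent of $K$. If $k=\QQ$, $\lambda$ is supported on the identity component, and $\varphi$ is the characteristic function of a lattice coset, then up to a constant it is a component of $\lambda(F^{\circ})$.

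A totally positive $T$ equals $Q(x)$ for some $x \in V^{n}$. With $z=x^{\perp}$, the $T$th coefficient is a positive multiple of
\begin{equation} \label{coef}
\int_{\UU(z)(\A_{f}) \backslash G(\A_{f})}\varphi(g^{-1}x)\lambda^{\natural}(z,g)\,dg.
\end{equation}

\begin{prop} \label{mod}
The map $Z_{\lambda}$ is a $G_{n}(\A_{f})$-equivariant map from $S(V_{f}^{n})$ to the holomorphic automorphic forms of weight $n+1$ on $G_{n}$.
\end{prop}

\begin{proof}
This is the argument of \cite{Zh} and \cite{Li1}, adapted to the boundary as in Section 6 of \cite{BRZ}. Let $Y$ be a special subvariety of dimension $m\geq1$. The functional $D\mapsto\lambda(\LL^{m-1}\cdot\overline{D})$ is well defined on divisor classes of the \emph{open} variety $Y$. For $m\geq2$ this holds because $\LL$ kills the boundary, and for $m=1$ because $\lambda$ kills the special boundary points.

Each Fourier--Jacobi coefficient with an index of size $n-1$ is a finite sum of products of a theta function with the image, under such a functional, of a series of special divisors on some $Y$. The latter series are modular by Theorem 3.5 of \cite{Li1}. Thus $Z_{\lambda}$ gives symmetric formal Fourier--Jacobi series, and these converge by Theorem C of \cite{Ra}. The sums are invariant under the rational Siegel parabolic and under $G_{1}(k)$, which together generate $G_{n}(k)$.
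\end{proof}

\section{Cuspidality \label{Cusp}}

\begin{prop} \label{Hodge}
If $n\geq2$, then $\xi_{Y}=o$ for every connected special subvariety $Y$ of positive dimension. Consequently every $Z_{\lambda}(\varphi)$ is a cusp form, and restriction to special subvarieties preserves $\Lambda^{0}$.
\end{prop}

\begin{proof}
First let $n=2$ and $\lambda\in\Lambda^{0}(V)$. Let $Z^{1}_{\lambda}(\varphi)$ be the form of weight 3 on $G_{1}$ with coefficients $\lambda(\LL \cdot Z(t,\varphi))$. We claim that it vanishes.

Suppose that it has a non-zero projection to a cuspidal representation $\sigma$. Let $P \subseteq G_{2}$ be the stabilizer of an isotropic line. The constant term of $Z_{\lambda}$ along $P$ is given by $Z_{\lambda}^{1}$, and $\GL_{1}(\A_{E})$ acts on it by $\chi_{V}|\cdot|_{E}^{3/2}=\chi_{V}\delta_{P}^{1/2}$. Its $\sigma$-part is therefore a non-zero equivariant map $\beta:S(V_{f}^{2}) \to J$. Here $J$ is the space of holomorphic vectors of weight 3 in the unitarily induced representation $\operatorname{Ind}_{P}(\chi_{V}\boxtimes\sigma)$, so it is semisimple.

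For $f \in J$ let $E(s,f)$ be the Eisenstein series, and let $M(s)$ be the intertwining operator. Unfolding the truncated series for large $\operatorname{Re}s$, as in IV.2 of \cite{MW}, gives with suitable normalizations
\[
\big\langle\wedge^{T}E(s,f),Z_{\lambda}(\varphi)\big\rangle=\frac{e^{sT}\langle f,\beta(\varphi)\rangle-e^{-sT}\langle M(s)f,\beta(\varphi)\rangle}{s}.
\]
The left side is holomorphic at 0, so $M(0)$ fixes the image of $\beta$. Hence $E(0,\beta(\varphi))$ has the constant term $2\beta(\varphi)$. Thus $E(0,J)$ has an irreducible summand $\Pi$ that is a quotient of $S(V_{f}^{2})$.

We now use the pullback formula (\S22 of \cite{Sh2}). Restrict a Siegel Eisenstein series $\mathbf{E}(s,\Phi)$ of weight 3 on $G_{3}$ to $G_{2} \times G_{1}$, and integrate it against a form in $\sigma$. The result is $E(s,f_{s})$, where $f_{s}$ is a product of local integrals that converge at $s=0$. The archimedean integrals are non-zero there. At the bad finite places, any section is obtained from a suitable $\Phi_{v}$ supported in the open orbit. The other places contribute
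\[
L^{S}(s+1,\sigma\times\chi_{V}^{-1})\big/\big(L^{S}(2s+3,\varepsilon)\zeta_{k}^{S}(2s+2)\big).
\]
This is non-zero at 0. It is also finite, since otherwise $\sigma$ would come globally from a line by (T3), and $\VV$ would be coherent by (T2). So $E(0,J)$ is a quotient of a multiple of the space of values $\mathbf{E}(0,\Phi)$.

At $s=0$ the space of finite sections $\Phi$ is the direct sum of the images of the spaces $S(B_{f}^{3})$, for the 3-dimensional $B_{f}$ (see \cite{KS}). The series $\mathbf{E}(0,\Phi)$ vanishes on the incoherent summands (see Section 2 of \cite{Li1}). Thus $\Pi$ is a quotient of $S(B_{f}^{2})$ for a totally positive global space $B$. By (T2) we get $B_{f} \cong V_{f}$, which contradicts the incoherence of $\VV$.

Hence $Z_{\lambda}^{1}(\varphi)$ is orthogonal to the cusp forms. By comparing constant terms, it is a fixed non-zero multiple of $\lambda(\LL^{2})$ times the Siegel--Weil Eisenstein series of $\varphi$. In the compact case $\lambda(\LL^{2})=0$ by definition. Otherwise choose $t=Q(x)>0$ with $x^{\perp}$ isotropic. The $t$th coefficient of $Z_{\lambda}^{1}(\varphi)$ vanishes for all $\varphi$, because $\xi_{C}=[s]$ for a non-compact special curve $C$. That of the Eisenstein series is a convergent product of local densities, and is non-zero for some $\varphi$. So again $\lambda(\LL^{2})=0$, and the claim is established.

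Apply the claim to the twists $\nu(\det g)\lambda(z,g)$, for all characters $\nu$ of $\UU(1)(k)\backslash\UU(1)(\A_{f})$. These separate the connected components of the Shimura curves. Hence $\xi_{C}=o=\xi_{X}$ for every connected special curve $C$ on a surface $X$.

Now let $n\geq3$. Two special curves in $\D$ that meet lie in a special surface, and any two special curves meet a third one. So all the classes $\xi_{C}$ on $X$ agree, and they equal $[s]$ if $X$ is non-compact. On every open $Y$, the class $\LL$ is a combination of special divisors, since a non-zero constant is not a modular form of positive weight. By induction every $\xi_{Y}$, including $\xi_{X}$, is a combination of classes $\xi_{C}$. The proposition follows.
\end{proof}

\section{The Unitary Case \label{Unit}}

Let $n\geq2$, and decompose the space of cusp forms of weight $n+1$ on $G_{n}$ into irreducible representations $\sigma$. Then $Z_{\lambda}=\sum_{\sigma}Z_{\lambda,\sigma}$, and $\lambda \mapsto Z_{\lambda,\sigma}$ is a $G(\A_{f})$-equivariant map
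\begin{equation} \label{proj}
\Lambda^{0}(V)\to\Theta(\sigma_{f})^{\vee}\subseteq\Hom_{G_{n}(\A_{f})}(S(V_{f}^{n}),\sigma_{f}).
\end{equation}
We say that $\sigma$ \emph{occurs} if this map is non-zero. We then write $\pi_{\sigma}$ for the unique irreducible submodule of $\Theta(\sigma_{f})^{\vee}$. In this case $\sigma$ comes from $(\VV,\chi_{V})$ at all places, and
\begin{equation} \label{Satake}
\chi_{V}^{-1}\otimes\psi(\sigma)=\psi(\pi_{\sigma})\boxplus1[n-1].
\end{equation}

The $T$th coefficient of $Z_{\lambda,\sigma}(\varphi)$ depends only on the restriction of $\varphi$ to $\{Q(x)=T\}$. It is therefore given by \eqref{coef} with a function $\lambda_{\sigma}(z,g)$ in place of $\lambda^{\natural}$, and $\lambda^{\natural}=\sum_{\sigma}\lambda_{\sigma}$. For fixed $K$, $z$, and $g$, only a finite set of $\sigma$, independent of $\lambda$, contributes. It follows from (T1) that $M_{K}$ is the direct sum of its eigenspaces for the unramified Hecke algebra. Moreover, if $\lambda|_{M_{K}}$ is non-zero and supported on the eigenspace of $\sigma$, then $\lambda^{\natural}$ generates $\pi_{\sigma,v}$ under $G(k_{v})$ for almost all $v$.

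\subsection{The Possible Parameters}

We call an occurring $\sigma$ of \emph{Albanese type} if $\psi(\pi_{\sigma})=\chi[n]\boxplus\mu$ for conjugate self-dual characters $\chi$ and $\mu$ with $L(\frac{1}{2},\chi)=0$.

\begin{prop} \label{param}
Let $\sigma$ occur. If $n\geq4$, or if $\psi(\pi_{\sigma})$ is automorphic, then $\sigma$ is of Albanese type. If $n=3$ and $\sigma$ is not of Albanese type, then $\chi_{V}^{-1}\otimes\psi(\sigma)=\tau[2]$. Here $\tau$ is a self-dual isobaric sum of unitary cuspidal representations, of rank 3 and trivial determinant, with no trivial summand.
\end{prop}

\begin{proof}
Write $\chi_{V}^{-1}\otimes\psi(\sigma)=\boxplus_{i}\tau_{i}[r_{i}]$. Suppose that some $r_{i}>n$. Then $\tau_{i}$ is a character and the other $r_{j}$ are smaller than $n$, so $L^{S}(s,\sigma\times\chi_{V}^{-1}\tau_{i}^{-1})$ has a pole at $\frac{r_{i}+1}{2}$. By (T3), $\sigma$ comes from a space of dimension less than $n$. This is impossible, as $\sigma$ has a non-singular Fourier coefficient. Thus all $r_{i} \leq n$.

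Assume that $1[n-1]$ is one of the summands. The function $L^{S}(s,\sigma\times\chi_{V}^{-1})$ has no pole at $\frac{n}{2}$. Indeed, by (T3) and (T2) a pole would give a global space that is everywhere isomorphic to $\VV$. The pole contributed by $1[n-1]$ must therefore be cancelled. A summand with $r_{i} \leq n-1$ contributes only values at points $\geq1$, so some $r_{i}$ equals $n$. Counting ranks, the parameter is $\chi[n]\boxplus\mu\boxplus1[n-1]$, and the cancellation forces $L(\frac{1}{2},\chi)=0$.

If $\psi(\pi_{\sigma})$ is automorphic, then our assumption holds by \eqref{Satake} and the uniqueness of isobaric decompositions. In general, let $\tau$ be the sum of the $\tau_{i}$ with $r_{i}=n-1$. By \eqref{Satake}, $q_{v}^{(n-2)/2}$ is a Satake eigenvalue at almost all $v$. By the bound of Jacquet and Shalika, $\tau_{v}$ must have the eigenvalue 1. Let $\omega$ be the central character of $\tau$. If $\tau$ has rank 1 or 2, it follows that $\tau=1$ or $\tau=1\boxplus\omega$, and the assumption holds again.

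The rank of $\tau$ is at most $\frac{2n}{n-1}$, so for $n\geq3$ the only case left is $n=3$ with rank 3. The eigenvalue 1 then gives $1\boxplus(\tau^{\vee}\otimes\omega)=\tau\boxplus\omega$. If 1 is not a summand of $\tau$, we conclude that $\omega=1$ and $\tau^{\vee}=\tau$.
\end{proof}

\subsection{Representations of Albanese Type}

Let $\sigma$ be of Albanese type, with characters $\chi$ and $\mu$, and let $\omega$ be the central character of $\pi_{\sigma}$.

\begin{lem} \label{struct}
There are a totally positive space $W$ of dimension $n$ and an admissible pair $(\fa,\chi)$ with the following properties.
\begin{enumerate}[(i)]
\item The function $\lambda_{\sigma}(z,\cdot)$ vanishes unless $z^{\perp} \cong W$.
\item For $z^{\perp}=W$, the functions $h\mapsto\lambda_{\sigma}(z,hg)$ on $\UU(W)(\A_{f})$ span the space $\tau_{\sigma}$ of theta functions for $(\fa,\chi)$ with central character $\omega$.
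\item The representation $\sigma$ has multiplicity one and is determined by $(\chi,W,\fa,\omega)$.
\item It consists of theta series of $W$ whose harmonic polynomial at each real place is $\det$ or $\overline{\det}$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $L^{S}(s,\sigma\times\chi_{V}^{-1}\chi^{-1})$ has a pole at $\frac{n+1}{2}$, so $\sigma$ comes globally from some $(W,\chi_{V}\chi)$ with $\dim W=n$. The index $T$ of a non-zero Fourier coefficient of $\sigma$ is represented by $W$ at every place, so $T \cong W$. This gives (i).

The twisted Jacquet module of $S(W_{f}^{n})$ at $T$ is $C_{c}^{\infty}(\UU(W)(\A_{f}))$. Hence that of $\sigma_{f}$ is the irreducible representation $\chi_{V}\chi(\det)\otimes\theta_{W}(\sigma_{f})^{\vee}$ of the stabilizer of $T$. By \eqref{coef}, the functions in (ii) span an irreducible automorphic representation $\tau_{\sigma}\cong\chi(\det)\otimes\theta_{W}(\sigma_{f})^{\vee}$, and (T1) gives $\psi(\tau_{\sigma})=\chi[n-1]\boxplus\chi\mu$.

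By (T3), every automorphic copy of $\tau_{\sigma}$ comes globally from a pair $(\fa,\chi)$. This pair is admissible since $\tau_{\sigma}$ is trivial at infinity, and it is unique by (T2). The theta functions of $(\fa,\chi)$ with central character $\omega$ form a semisimple module, which is irreducible by (T1). So $\tau_{\sigma}$ has multiplicity one and equals this module, which gives (ii).

A copy of $\sigma$ is determined by its $T$th Fourier coefficient, hence by an automorphic realization of $\tau_{\sigma}$. Together with (T1) this gives (iii). Finally, the only pluriharmonic polynomials on $n \times n$ matrices that produce the scalar weight $n+1$ are the multiples of $\det$ and of $\overline{\det}$ (see \cite{KV}). The resulting theta series are cusp forms that are not all orthogonal to $\sigma$, so (iv) follows from (iii).
\end{proof}

\begin{prop} \label{detect}
The map \eqref{proj} is non-zero on $\Lambda_{\Alb}(V)$, and $\pi_{\sigma}$ is a quotient of $\omega_{V,f}^{\fa,\chi}$.
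\end{prop}

\begin{proof}
Choose $\lambda$, supported on the eigenspace of $\sigma$ in $M_{K}$, and $z$ with $\lambda_{\sigma}(z,1)\neq0$. Write $z^{\perp}=W=w \oplus U$ with $w$ a line, and put $V_{2}=z \oplus w$. For a character $\xi$ of $\UU(w)(k)\backslash\UU(w)(\A_{f})$, let $\mathcal{P}(f)=\int f(z,t)\xi(t)^{-1}dt$ be the period over this group. Choose $\xi$ with $\mathcal{P}(\lambda_{\sigma})\neq0$. By Lemma \ref{struct}(ii), there are $\phi_{w}$ and $\phi_{U}$ for the pair $(\fa,\chi)$ such that
\begin{equation} \label{two}
\int\Theta_{w}(t\phi_{w})\xi(t)^{-1}dt\neq0\qquad\text{and}\qquad\int\Theta_{U}(t\phi_{U})\xi(t)\omega(t)^{-1}dt\neq0,
\end{equation}
where $t$ acts as a scalar. Let $\chi_{2}$ be the base change of $\xi$ divided by $\chi$. The first condition and (T4) give $L(\frac{1}{2},\chi_{2})\neq0$. By (T2), it also shows that $\xi$ and $\chi$ determine $\fa$. Lemma \ref{struct}(iii) therefore yields the following statement.
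\begin{itemize}
\item[($*$)] Let $\sigma'$ be of Albanese type with the same $\chi$ and $\omega$. If $\mathcal{P}(\lambda'_{\sigma'})\neq0$ for some $\lambda'$, then $\sigma'=\sigma$.
\end{itemize}
In particular $\mathcal{P}(\lambda^{\natural})\neq0$.

By Proposition \ref{Hodge}, the restriction of $\lambda$ to $\Sh(V_{2})$ lies in $\Lambda_{\Alb}(V_{2})$. So one of its isotypic components, of type $\rho$ say, has a non-zero period. The central character of $\rho$ is $\xi$. For almost all $v$, the representation $\rho_{v}$ is a quotient of $\pi_{\sigma,v}$, which comes from a line with the character $\chi$. Hence $\psi(\rho)=\chi\boxplus\chi_{2}$. By Lemma \ref{endo} we get $\mathcal{P}((\eta\theta_{V_{2}}(\phi))^{\natural})\neq0$ for some $\eta$, some admissible pair $(\fa',\chi')$ with $\chi'\in\{\chi,\chi_{2}\}$, and some $\phi$.

By \eqref{restr}, this functional extends to a functional $\eta\theta_{V}(\phi\otimes\phi'_{U})\in\Lambda_{\Alb}(V)$, which has a non-zero component at some $\sigma'$. Then $\pi_{\sigma'}$ is a quotient of $\omega_{V,f}^{\fa',\chi'}$. By Proposition \ref{param}, $\sigma'$ is of Albanese type and $L(\frac{1}{2},\chi')=0$. Thus $\chi'=\chi$. As $\xi$ is a quotient of $\omega_{w,f}^{\fa',\chi}$, (T2) and admissibility give $\fa'\cong\fa$.

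We may therefore take for $\phi'_{U}$ the vector $\phi_{U}$ of \eqref{two}. Let $\lambda'$ be the projection of $\eta\theta_{V}(\phi\otimes\phi_{U})$ to the central character $\omega$. Its period is that of $\eta\theta_{V_{2}}(\phi)$ times the second integral in \eqref{two}, so it is non-zero. Now ($*$) gives $\lambda'_{\sigma}\neq0$, and both assertions follow.
\end{proof}

The next proof uses the doubling see-saw, as in the proof of Howe duality in \cite{GaT}.

\begin{lem} \label{irred}
The module $\Theta(\sigma_{f})$ is irreducible.
\end{lem}

\begin{proof}
We work at one finite place, and write $\Theta=\Theta(\sigma_{v})$ and $\pi=\pi_{\sigma,v}$. Since $\Theta$ is indecomposable, all of its constituents have the cuspidal support of $\pi^{\vee}$. If $\pi$ is supercuspidal, then the place is non-split and $\Theta$ is semisimple, so we are done. Otherwise we use that $\pi$ comes from a line. By Kudla's theorem on cuspidal supports \cite{Ku1}, or directly at a split place, its real exponents have absolute value at most $\frac{n-1}{2}$, and this value is attained.

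By Rallis' theorem (see \cite{MVW}), the $G_{n}$-coinvariants of $S(V_{v}^{n})\otimes\overline{S(V_{v}^{n})}$ form a submodule $R$ of the degenerate principal series $I=I(\frac{n-1}{2})$ of $\UU(V_{v}\oplus-V_{v})$. As $\sigma_{v}$ is unitary, there is a surjection $R\to\Theta\boxtimes\overline{\Theta}$ of $G \times G$-modules.

This surjection extends to $I$. Indeed, by Theorems 1.2 and 1.3 of \cite{KS} we have $R=I$ at a split place. At a non-split place, $I/R$ is the module attached to the anisotropic skew-Hermitian plane. Under the first factor it is a direct sum of irreducible representations coming from that plane. Their exponents lie in $\frac{n}{2}+\mathbb{Z}$ by \cite{Ku1}, so their cuspidal supports differ from that of $\Theta$. Hence the obstruction in $\operatorname{Ext}^{1}$ vanishes.

Under the first factor, every irreducible subquotient of $I/C_{c}^{\infty}(G)$ has an exponent $\pm\frac{n}{2}$. This is Lemma \ref{Mackey}(i) at a split place, and follows from the filtration in Lemma 3.1 of \cite{GaT} otherwise. Therefore $C_{c}^{\infty}(G)$ already surjects onto $\Theta\boxtimes\overline{\Theta}$. For every small $K$, the space $\Theta^{K}\otimes\overline{\Theta}^{K}$ is then cyclic under the Hecke algebra of the first factor. Counting dimensions, this algebra surjects onto $\operatorname{End}(\Theta^{K})$, so $\Theta$ is irreducible.
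\end{proof}

\subsection{Threefolds}

To exclude the second alternative in Proposition \ref{param}, we need further relations on surfaces.

\begin{prop} \label{surface}
Let $n=2$, let $x \in V$ be totally positive, and let $V_{x}=x^{\perp}$. Let $b\in\Pic^{0}(\Sh(V_{x}))\otimes\CC$ be the image of a theta class under a natural transformation $\eta$. Then the pushforward of $b$ to $\Sh_{K}(V)^{\tor}$ is a sum of generalized Hecke eigenvectors with automorphic eigenvalues.
\end{prop}

\begin{proof}
Let $(\fa,\chi)$ be the pair of the theta class, and write $b_{V}=\eta\theta_{V}$. Let $N_{K}$ be the span of the boundary 0-cycles and of the classes $\LL \cdot b_{V}(\phi)$ of level $K$. The Hecke action on $N_{K}$ factors through the action on theta classes and on $H^{0}$ and $H^{1}$ of the boundary curves. The latter two are induced from Hecke characters of a torus. So the assertion holds for all elements of $N_{K}$, and we may work modulo $N_{K}$.

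Let $\lambda$ be a functional that kills $N_{K}$. Then $D\mapsto\lambda(b_{V}(\phi)\cdot\overline{D})$ is well defined on the divisor classes of the open surface, and it kills $\LL$. For all $\phi\in\omega_{V,f}^{\fa,\chi}$ and $\varphi \in S(V_{f})$, the modularity of special divisors shows that
\begin{equation} \label{leaf}
\sum_{t\gg0}\lambda\big(b_{V}(\phi) \cdot Z(t,\varphi)\big)q^{t}
\end{equation}
is a cusp form of weight 3 on $G_{1}$. It is normalized by the volume of the level, as before.

Let $A$ be the sum of $\fa$ and a hyperbolic plane, so that $G_{1}\subseteq\UU(A)$. The group $\UU(A)\times\UU(\VV)$ acts on the mixed model $\omega_{\VV}^{\fa,\chi} \otimes S(\VV)$. Let $\Phi$ be a vector whose archimedean part is the vacuum. Given $t$, choose $y \in V$ with $Q(y)=t$, and put
\[
f_{t}(g)=\int_{\UU(V_{y})(\A_{f}) \backslash G(\A_{f})}(\Theta_{Ey}\otimes\beta_{y,h})\big((\omega(g,h)\Phi)(y)\big)\,dh,\qquad g\in\UU(A)(\A).
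\]
Here $\Theta_{Ey}$ is the theta functional on the full ad\`{e}lic Weil representation of the line $Ey$. The functional $\beta_{y,h}$ is the projection to the vacuum at infinity. On the finite part, it sends $\phi'$ to the value of $\lambda$ on the normalized pushforward of $b_{V_{y}}(\phi')$ along the $h$-translate of $\Sh(V_{y})$.

We check the hypotheses of Theorem \ref{conv}. The unipotent radical of the parabolic subgroup acts on the value at $y$ through the Heisenberg group of $Ey$, whose rational points fix $\Theta_{Ey}$. Its center acts by the character attached to $t$. The vacuum is a lowest weight vector of scalar type. By \eqref{restr}, the restriction of $\sum_{t}f_{t}$ to $G_{1}(\A)g_{f}$ is the series \eqref{leaf} for $\omega(g_{f})\Phi$. These restrictions determine the $f_{t}$ by continuity, and they show that the rational Levi subgroup permutes the $f_{t}$. For $\UU(\fa)(k)$ this uses that the vacuum of $\VV$ and the vectors defining $\theta_{V}$ have the same weight under $\UU(\fa)(k_{\infty})$.

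Thus $f_{\lambda}(\Phi)=\sum_{t}f_{t}$ is a cusp form on $\UU(A)$. For fixed $\Phi$ it lies in a finite-dimensional space that is independent of $\lambda$. By (T1), the unramified Hecke action on $\lambda$ corresponds, up to a twist, to that on this space, whose eigenvalues are automorphic by (T5). Finally, let $b=b_{V_{x}}(\phi')$. Take $\Phi=\phi'\otimes\phi_{x}\otimes\varphi$ with $\Theta_{Ex}(\phi_{x})\neq0$ and with $\varphi$ concentrated near $x$, and average it over $K$. Then $f_{Q(x)}(1)$ is a fixed non-zero multiple of the value of $\lambda$ on the pushforward of $b$. This gives the assertion.
\end{proof}

\begin{prop} \label{three}
If $n=3$, then every $\sigma$ that occurs is of Albanese type.
\end{prop}

\begin{proof}
Suppose that $\chi_{V}^{-1}\otimes\psi(\sigma)=\tau[2]$ as in Proposition \ref{param}. At almost all split places $\tau_{v}=\{1,\beta,\beta^{-1}\}$, with $q_{v}^{-1/2}<|\beta|<q_{v}^{1/2}$. There $\pi_{\sigma,v}$ is a quotient of the module $I$ of Lemma \ref{Mackey} for $m=2$ and the characters $\beta^{\pm1}$.

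Choose $\lambda$ supported on the eigenspace of $\sigma$, and $z$ with $\lambda^{\natural}(z,1)\neq0$. Let $W=z^{\perp}$, and let $\tau_{W}$ be an irreducible constituent of the automorphic representation of $\UU(W)$ generated by $\lambda^{\natural}(z,\cdot)$. By Lemma \ref{Mackey}(ii), its parameter is $\tau_{v}$ at almost all split places. So its parameter in (T5) has all $r_{i}=1$. Since $\tau_{W}$ is cohomological, it is tempered (see \cite{Ca}). The inert places then do not affect the poles of Rankin--Selberg $L$-functions at 1, and so $\psi(\tau_{W})=\tau$. In particular $\tau$ has the infinitesimal character of the trivial representation.

\emph{Step 1: $\tau$ is the parameter of a holomorphic cusp form of weight 3 on the quasi-split group $\UU(2,1)$.} If $\tau$ is cuspidal, this follows from the multiplicity formula (\cite{Rog}, \cite{Mok}). A sum of three characters is impossible: being self-dual, of trivial determinant, and with no trivial summand, it would consist of quadratic characters. There remains the case $\tau=\delta\boxplus\tau_{2}$, with $\delta\neq1$ quadratic and $\tau_{2}\cong\tau_{2}\otimes\delta$ cuspidal of determinant $\delta$. Here the multiplicity formula imposes one sign condition. It can be met if $\tau_{2,v}$ is a discrete parameter of $\UU(2)$ at some finite place, because both signs then occur in the local packet.

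The function $L^{S}(s,\sigma\times\chi_{V}^{-1}\delta)$ has a pole at $\frac{3}{2}$, so $\sigma$ comes globally from some $(B,\chi_{V}\delta)$ with $\dim B=4$. If $\delta$ were trivial at all non-split places, then (T2) would make $\VV$ coherent. Hence $\delta_{v}\neq1$ at a non-split place $v$, which is necessarily finite.

Suppose that $\tau_{2,v}$ is not discrete. Then it is the sum of a character $\kappa$ and its conjugate dual, which must be $\kappa\delta_{v}$. Both are quadratic and non-trivial. The local packet of $\tau[2]$ is induced from $\GL_{2}\times\UU(1,1)$. So the cuspidal support of $\sigma_{v}$ is represented by $\chi_{V}\kappa|\cdot|^{\pm1/2}$ and $\chi_{V}\delta_{v}|\cdot|^{1/2}$. But $\sigma_{v}$ comes from $(V_{v},\chi_{V})$, and the Witt index of $V_{v}$ is at most 2, so by \cite{Ku1} this support contains $\chi_{V}|\cdot|^{\pm1/2}$. This contradiction completes the step.

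\emph{Step 2: $L(\frac{1}{2},\tau\times\chi^{-1})\neq0$ for some $\chi$ with $\chi|_{\A^{\times}}=\varepsilon$ and $m=\pm1$ at all real places.} The form of Step 1 has a non-zero Fourier--Jacobi coefficient. Decomposing it under the compact factor $\UU(1)$ of the Levi subgroup, we obtain a non-zero Fourier--Jacobi period against a Weil representation of $\UU(1)$, with some splitting character $\chi$.

At a real place the period is non-zero on the vacuum, whose weight is $\frac{e+m}{2}$. A holomorphic 2-form has the $\UU(1)$-weight of the raising operator in the abelian variable, which is $e$. Hence $m=e$. The non-vanishing of the period implies that of the central value (see \cite{BLX}).

\emph{Step 3: a component on a curve.} By (T4), $\tau_{W}$ comes globally from some $(A,\chi)$ with $\dim A=3$. Since $m=\pm1$, the trivial representation of the compact group $\UU(3)$ occurs in the Fock model only for $A$ of signature $(2,1)$ or $(1,2)$, where it contains the vacuum. So $A$ is the sum of a line $\fa$ and a hyperbolic plane, and the theta lift of $\tau_{W}$ contains a non-zero holomorphic form of positive weight. This form has a non-zero Fourier--Jacobi coefficient of index $Q(x)$, for some non-zero $x \in W$. In the mixed model this coefficient unfolds to periods of $\tau_{W}$ over $[\UU(W')]$, with $W'=W \cap x^{\perp}$, against theta functions for $(\fa,\chi)$. Thus the restriction of $\tau_{W}$ to $[\UU(W')]$ has a constituent $\rho'$ whose parameter contains $\chi$.

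Let $V_{2}=z \oplus Ex$. Restrict the functionals in the module generated by $\lambda$ to the curves $\Sh(V_{2})h'$, for $h'\in\UU(W')(\A_{f})$. The resulting representation of $\UU(V_{2})\times\UU(W')$ is semisimple. It has a constituent $\rho\boxtimes\rho'$ that is non-zero on the averaged special points above $z$. At almost all split places $\rho_{v}\boxtimes\rho'_{v}$ is a quotient of $\pi_{\sigma,v}$, and $\rho_{v}$ is tempered. Lemma \ref{Mackey}(i) gives $\rho_{v}\cong\rho_{v}'^{\vee}$. Hence $L^{S}(s,\rho\times\chi)$ has a pole at 1, and Lemma \ref{endo} applies to $\rho$.

\emph{Step 4: the contradiction.} Projecting an averaged special point to the part of $\Pic^{0}(\Sh(V_{2}))\otimes\CC$ that is dual to $\rho$, we obtain a class $c$ with $\lambda'(c)\neq0$ for some $\lambda'$ in the module generated by $\lambda$. This class is a combination of averaged special points. By Lemma \ref{endo} it is also a sum of images of theta classes.

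Push $c$ forward to a special surface $\Sh(V_{3})$, with $V_{2} \subseteq V_{3} \subseteq V$. By Propositions \ref{surface} and \ref{param}, it lies in the eigenspaces of Albanese type of that surface. So at almost all split places, the restriction of $\pi_{\sigma,v}$ to $\GL_{3}$ has an irreducible quotient with cuspidal support $\chi'[2]\boxplus\mu'$, for unitary $\chi'$ and $\mu'$. Only one of these three characters has an exponent strictly between $-\frac{1}{2}$ and $\frac{1}{2}$. This contradicts Lemma \ref{Mackey}(ii), by which the support contains both $\beta$ and $\beta^{-1}$.
\end{proof}

\subsection{Conclusion of the Proof \label{conclusion}}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{param} and \ref{three}, every $\sigma$ that occurs is of Albanese type. The modules $\Theta(\sigma_{f})^{\vee}$ are irreducible by Lemma \ref{irred}, and pairwise non-isomorphic by (T1) and Lemma \ref{struct}(iii). Proposition \ref{detect} thus shows that $\Lambda_{\Alb}(V)$ surjects onto any finite direct sum of them.

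Let $c \in M_{K}$ lie in the Albanese kernel, and let $\lambda\in\Lambda^{0}(V)^{K}$. Choose $\lambda'\in\Lambda_{\Alb}(V)^{K}$ with $\lambda'_{\sigma}=\lambda_{\sigma}$ for the finitely many $\sigma$ that contribute to $c$. Then $\lambda(c)=\lambda'(c)=0$. Hence $c=0$.

Now let $c=\sum_{i}a_{i}([z_{i},g_{i}]-o)$ be any complex combination in the Albanese kernel. Let $t\in\UU(1)(k)\backslash\UU(1)(\A_{f})$ act on special points by $[z,g]\mapsto[z,tg]$, with $t$ viewed in $\UU(z)$. By Shimura reciprocity and Hilbert's Theorem 90, this action is induced by $\operatorname{Aut}(\CC/E)$. It therefore preserves rational equivalence, the base classes, and the Albanese kernel. So we may assume that $c$ is an eigenvector, for a character $\nu$. After pulling back to a smaller $K$, we can multiply $c$ by the locally constant function $\nu\circ\det$. This invertible operation preserves the Albanese kernel and takes $c$ into $M_{K}$. Thus $c=0$.

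It follows that an integral class as in the theorem with trivial Albanese image is torsion. It then vanishes by Rojtman's theorem \cite{Roj}.
\end{proof}

For $n=2$ the same proof applies to every $c$ that is a Hecke eigenvector with automorphic eigenvalues, by Proposition \ref{param}. Theorem \ref{series} follows from Propositions \ref{mod} and \ref{Hodge}, Theorem \ref{main}, Lemma \ref{struct}(iv), and Appendix \ref{NonVan}.

\section{The Orthogonal Case \label{Orth}}

In this section $V$ is a quadratic space of signature $(n,2)$ over $\QQ$. We regard Hermitian spaces, and quadratic spaces over totally real fields, as rational quadratic spaces via the trace. By the Hasse--Minkowski theorem, an embedding of quadratic spaces of codimension at least 3 exists as soon as it exists at the real places. Morphisms of open Shimura varieties induce maps on $\CH_{0}$ of smooth compactifications, since this group is a birational invariant.

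\begin{prop} \label{orbit}
Let $z$ be a CM point with $4[E_{z}:\QQ]<n$. Then $[\gamma z]=[z]$ in $\CH^{n}(X^{\tor})_{\QQ}$ for all $\gamma\in\Spin(V)(\QQ)$.
\end{prop}

\begin{proof}
Let $\lambda$ be a functional on the 0-cycles of the ad\`{e}lic Shimura variety of $\SO(V)$, and put $f(g)=\lambda(z,g)$. Write $E=E_{z}$, $T=T_{z}$, and $W=T^{\perp}$. Then $f$ is left invariant under $\SO(W)(\QQ)$. We must show that it is left invariant under $\Spin(V)(\A_{f})$.

By the bound on $n$, the space $W$ contains a totally positive 3-dimensional Hermitian space $W_{1}$ over $E$, with codimension at least 3. Let $V_{1}=T \oplus W_{1}$. For every $g$, the pullback of $\lambda$ to the $g$-translate of the threefold $\Sh(V_{1})$ is the sum of a locally constant function and an element $\lambda_{g}\in\Lambda^{0}(V_{1})$. Expand $\lambda_{g}(z,\cdot)$ in characters of $\UU(T)$, and apply Proposition \ref{three} and Lemma \ref{struct} to the twists of $\lambda_{g}$ by $\nu\circ\det$. This shows that $h\mapsto\lambda_{g}(z,h)$ is a sum of theta functions on $\UU(W_{1})$ attached to lines.

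Let $p$ be a large prime that splits completely in $E$, and choose self-dual lattices in $W_{1}\otimes\QQ_{p}$ (as a Hermitian space) and in its complement. Let $H\cong\SL_{3}(\QQ_{p})$ be one factor of $\SU(W_{1})(k\otimes\QQ_{p})$. For $m\geq1$, let $H_{m} \subseteq H$ and $K_{m}\subseteq\SO(W)(\QQ_{p})$ be the principal congruence subgroups. The Weil representation of $H$ is $S(\QQ_{p}^{3})$. A character of $H_{m}/H_{m+1}=\mathfrak{sl}_{3}(\mathbb{F}_{p})$ that occurs in it is trivial on the annihilator of a vector. So it is given by a matrix $(a_{ij})$ of rank at most 1 modulo scalars, and it satisfies
\begin{equation} \label{cubic}
a_{12}a_{23}a_{31}=a_{21}a_{32}a_{13}.
\end{equation}

Let $\mathcal{U}$ be the space of automorphic forms on $\SO(W)$ spanned by the functions $h \mapsto f(hg)$. Let $e$ be the idempotent of a character of $H_{m}/H_{m+1}$ that violates \eqref{cubic}. We have shown that $(eu)(1)=0$ for all $u\in\mathcal{U}$. As $e$ commutes with translations away from $p$, the function $eu$ vanishes on $\SO(W)(\QQ)\SO(W)(\A_{f}^{p})$. This set is dense by weak approximation, so $e\mathcal{U}=0$. This density step is in the spirit of Burger and Sarnak \cite{BS}.

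Hence if a character $a\in\mathfrak{so}(W)(\mathbb{F}_{p})$ of $K_{m}/K_{m+1}$ occurs in $\mathcal{U}$, then all of its conjugates satisfy \eqref{cubic}. For large $p$, the Lang--Weil estimate extends this to the conjugates over $\overline{\mathbb{F}}_{p}$. If $a\neq0$, the closed cone that they generate contains all highest weight vectors $u \wedge u'$, where $u$ and $u'$ span an isotropic plane. Since $W_{1}$ has codimension at least 3, the projections of $u$ and $u'$ to $W_{1}$ can be generic. This gives a generic $3\times3$ matrix of rank 2, which violates \eqref{cubic}. So $a=0$ for every $m$, and $K_{1}$ acts trivially on $\mathcal{U}$. So does the normal subgroup that it generates, which contains $H$.

A sum of theta functions as above that is invariant under $H$ is zero. Therefore $f(g)$ is the value of $\lambda$ on the base class of the $g$-translate of the identity component of $\Sh(V_{1})$. By strong approximation, $f$ is left invariant under the finite ad\`{e}lic points of $\SU(V_{1})$.

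For any prime $l$, the elements of $\SO(V)(\QQ_{l})$ that fix $f$ on the left form a closed subgroup. It contains the non-compact group $\SU(V_{1})(k\otimes\QQ_{l})$. It is normalized by $\SO(W)(\QQ)$, and hence by $\SO(W)(\QQ_{l})$. The Lie algebra of $\SU(V_{1})$ contains injective elements of $\Hom(T,W)\subseteq\mathfrak{so}(V)$. So the Lie algebra of our subgroup contains $\Hom(T,W)$, which generates $\mathfrak{so}(V)$. Being open and non-compact, the subgroup contains the image of $\Spin(V)(\QQ_{l})$ by the theorem of Tits (see \cite{Pr}). As $l$ is arbitrary, the proposition follows.
\end{proof}

\begin{lem} \label{curve}
Let $z$ be as in Proposition \ref{orbit}, and let $C$ be a Shimura curve through $z$. Then $[z]$ is the image in $\CH^{n}(X^{\tor})_{\QQ}$ of the Hodge class of $C$, normalized to have degree 1.
\end{lem}

\begin{proof}
Let $H\to\Spin(V)$ be the simply connected group defining $C$. Pull back a functional from $X^{\tor}$ to $C$, and subtract a multiple of the degree so that it kills the Hodge class. Under $H(\A_{f})$, the result generates a sum of irreducible constituents of $H^{1}$ of the tower of curves, and none of these is trivial. It is constant on $H(\QQ)z$ by Proposition \ref{orbit}, so it vanishes there.
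\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
The Albanese variety of $X^{\tor}$ is trivial (see \cite{Ma}), so by \cite{Roj} we may work with rational coefficients.

Let $z$ and $z'$ have the same real field $k\subseteq\RR$. Choose a quadratic space $V_{k}$ over $k$ of signature $(3,2)$ at the given place and $(5,0)$ at the others. It contains $T_{z}$ and $T_{z'}$, and it embeds into $V$. By Witt's theorem, some isometry of $V$ moves $T_{z}$ into $V_{k}$. After composing it with the conjugation of $T_{z}$ if necessary, and with reflections in $T_{z}^{\perp}$, we may assume that it comes from $\Spin(V)(\QQ)$. Here we use that $T_{z}^{\perp}$ represents all positive rationals. The same applies to $z'$.

By Proposition \ref{orbit} we may thus assume that $z$ and $z'$ are given by $k$-rational planes in $V_{k}$. Two such planes that share a line lie on a Shimura curve, so they have the same class by Lemma \ref{curve}. Two nearby planes $\langle e_{1},e_{2} \rangle$ and $\langle e_{1}',e_{2}' \rangle$ are joined in this way through $\langle e_{1},e_{2}' \rangle$. The domain of $V_{k}$ is connected and the rational planes are dense in it, so $[z]=[z']$. Denote this class by $c_{k}$.

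Let $k'/k$ be a totally real quadratic extension with $8[k':\QQ]<n$, and let $E/k$ be any CM extension. Take a CM point $z$ with $E_{z}=Ek'$. Then $T_{z}$ is a Hermitian plane over $E$ that is indefinite at exactly one place. Its Shimura curve contains $z$, as well as CM points with the field $E$. Lemma \ref{curve} gives $c_{k'}=c_{k}$.

Next let $3\leq[k:\QQ]\leq9$, so that $n\geq25$. Then $V$ contains the space $V_{0}$ of signature $(19,2)$ attached to K3 surfaces of degree 2. Its domain $\D_{0}$ contains a special point $z_{1}$, and a CM point $z_{2}$ with real field $k$ since $2[k:\QQ]\leq18$. The moduli space $\Gamma_{0}\backslash\D_{0}$ is unirational, being dominated by the space of plane sextics. Let $\Gamma_{1}\subseteq\Gamma_{0}$ be a neat normal subgroup of finite index that maps into $\Gamma$. On an equivariant smooth compactification of $\Gamma_{1}\backslash\D_{0}$, the sums of the $\Gamma_{0}/\Gamma_{1}$-translates of $z_{1}$ and of $z_{2}$ have the same rational class. Pushing forward to $X^{\tor}$ gives $c_{k}=c_{\QQ}$.

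Finally, apply Lemma \ref{curve} to a non-compact special curve. Its Hodge class is a combination of cusps, and these lie over 0-dimensional cusps of $X$. So $c_{\QQ}=[s]$ by Theorem 1.1 of \cite{Ma}. By Proposition A.2 of \cite{BRZ}, every $Z(T,\underline{\mu})$ is represented by special points. Hence $F^{\circ}=0$ for $n\geq9$, and the proof is complete.
\end{proof}

\appendix

\section{Convergence on $\UU(2,1)$ \label{Conv}}

Let $d=[k:\QQ]$, and let $A$ be the sum of a line and a hyperbolic plane, so that $G_{1}\subseteq\UU(A)$. Let $P=MN$ be the stabilizer of an isotropic line $\infty$ of that plane.

\begin{thm} \label{conv}
Let $f_{t}$, for totally positive $t \in k$, be functions on $N(k)\backslash\UU(A)(\A)$ with the following properties.
\begin{enumerate}[(a)]
\item They are holomorphic of a fixed scalar type at infinity, and have a common level $K$.
\item The center of $N(\A)$ acts on $f_{t}$ by the character attached to $t$, and left translation by $M(k)$ permutes the $f_{t}$.
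\item For each $g_{f}$, the restriction of $\sum_{t}f_{t}$ to $G_{1}(\A)g_{f}$ is the Fourier expansion of a holomorphic cusp form of weight 3.
\end{enumerate}
Then $f=\sum_{t}f_{t}$ converges to a cusp form on $\UU(A)$.
\end{thm}

\begin{proof}
The symmetric domain is a product of $d$ balls. It has coordinates $(\tau,u)\in\CC^{d}\times\CC^{d}$ and heights $y=\operatorname{Im}\tau-\kappa|u|^{2}\in\RR_{>0}^{d}$, for a fixed totally positive $\kappa$. We have
\[
|f_{t}(g_{\infty}g_{f})|=\Nm(y)^{3/2}e^{-2\pi\Tr(ty)}\|\vartheta_{t}(u,g_{f})\|.
\]
Here $\vartheta_{t}$ is a holomorphic section of a Hermitian line bundle on a complex torus, whose curvature is constant, positive, and $O(\Tr t)$. Let $\mathcal{C}$ be a finite set of representatives for $P(k)\backslash\UU(A)(\A_{f})/K$. Let $m(Q)$ be 1 plus the maximum of $\|\vartheta_{t}(u,g_{f})\|$ over all $u$, $g_{f}\in\mathcal{C}$, and $\Tr t \leq Q$. Only $t$ in a fixed lattice contribute.

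For $u \in E$, the \emph{leaf} with constant coordinate $u$ is an $N(k)$-translate of the domain of $G_{1}$. By (c), $f$ is a cusp form on each leaf. We shall use the following remark. Suppose that an isotropic vector in a fixed lattice has majorant at most $Y$ at $g_{\infty}$, at every place. Then some $\gamma\in\UU(A)(k)$ moves its line to $\infty$, moves $g_{f}$ into $\mathcal{C}K$, and moves $g_{\infty}$ to a point whose heights are all $\gg1/Y$. Indeed, the image of the vector lies in a fixed lattice in the line $\infty$, and after adjusting $\gamma$ by a unit its absolute values are all $\gg1$.

\emph{Step 1: a bound on leaves.} We follow Pollack's method \cite{Po} of absorbing the tail of a Fourier expansion. For large $Q$ put $R=Q^{0.48}$ and $B=Q^{0.98}$. Let $\mathcal{S}$ be the set of fractions $u=\alpha/\beta$ with $\alpha,\beta\in\mathcal{O}_{E}$ and $|\beta| \leq R$ at all places. For $u\in\mathcal{S}$ and $g_{f}\in\mathcal{C}$, let $\Sigma$ be the supremum of $|f|$ on the leaf of $u$, which is finite.

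Up to bounded denominators, the plane of this leaf contains the integral isotropic vectors $(1,0,0)$ and $\beta\overline{\beta}\cdot(*,u,1)$. After scaling one of them by a fixed element, they span an $\mathcal{O}_{k}$-lattice that consists of isotropic vectors. By Minkowski's theorem, at any point of the leaf this lattice has a non-zero vector of majorant $\ll R^{2}$ at every place. By (b), (c), and the remark, the value of $|f|$ at that point is a value at heights $y \gg R^{-2}$ on another leaf, with the same supremum $\Sigma$.

On that leaf, Hecke's estimate gives $\|\vartheta_{t}\|\ll\Sigma\Nm(t)^{3/2}$. So the terms with $\Tr t>B$ contribute at most $\Sigma/2$ for large $Q$, and the others contribute $O(B^{d}m(B))$. Thus $\Sigma \ll B^{d}m(B)$. Applying Hecke's estimate again gives
\begin{equation} \label{sample}
\|\vartheta_{t}(u,g_{f})\| \ll Q^{3d}m(B)\qquad\text{for }u\in\mathcal{S}\text{ and }\Tr t \leq Q.
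\end{equation}

\emph{Step 2: convergence.} Put $r=Q^{-0.45}$ and $\delta=R^{-2}$. The set $\mathcal{S}$ is $\delta$-separated, and we claim that it has $\gg(r/\delta)^{2d}$ points in every ball of radius $r$. Indeed, there are $\gg R^{4d}r^{2d}$ pairs $(\alpha,\beta)$ with $R/2\leq|\beta| \leq R$ and $\alpha/\beta$ in the ball. The fractions whose denominator ideal $\mathfrak{d}$ has norm at most $\epsilon R^{2d}$ account for
\[
\ll\sum_{\mathfrak{d}}\frac{R^{2d}}{\Nm\mathfrak{d}}\big(1+r^{2d}\Nm\mathfrak{d}\big) \ll R^{2d}\log R+\epsilon R^{4d}r^{2d}
\]
of these pairs. Each other fraction accounts for $O(1/\epsilon)$ pairs. A small fixed $\epsilon$ gives the claim.

Let $\vartheta_{t}\neq0$ with $\Tr t \leq Q$ have its maximal norm at $u_{0}$, and put $\phi=\log(\|\vartheta_{t}\|/\|\vartheta_{t}(u_{0})\|)\leq0$. The function $\phi+CQ|u-u_{0}|^{2}$ is plurisubharmonic. So the integral of $\phi$ over the ball of radius $2r$ about $u_{0}$ is at least $-O(Qr^{2d+2})$. By Jensen's formula, the divisor of $\vartheta_{t}$ has volume $O(Qr^{2d})$ in this ball.

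Consider the balls of radius $\delta/4$ about the points of $\mathcal{S}$ within distance $r$ of $u_{0}$. By Lelong's inequality, only $O(Qr^{2d}\delta^{2-2d})$ of them meet the divisor. This is a negligible fraction, since $Q\delta^{2}\to0$. On each of the others $\phi$ is superharmonic, so its value at the center is at least its mean. Summing over these balls and using $\phi\leq0$, we find $u\in\mathcal{S}$ with $\phi(u)\geq-O(Qr^{2})$.

Together with \eqref{sample} this gives $m(Q)\leq\exp(O(Q^{0.1}))m(Q^{0.98})$, and hence $\log m(Q) \ll Q^{0.1}$. So $f$ converges and is invariant under $P(k)$. Moreover $\log|f| \leq O(Y^{1/9})$ at points whose heights are all at least $1/Y$, for $Y\geq1$.

\emph{Step 3: local boundedness.} Fix $g_{f}$. For a cusp $c=\gamma^{-1}\infty$ let $f_{c}(g)=f(\gamma g)$, viewed as a holomorphic section of a homogeneous line bundle. By (c) we have $f_{c}=f_{c'}$ on the leaf joining $c$ and $c'$. We claim that the $f_{c}$ are uniformly bounded on compact sets.

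Start at a point of a compact set where $v=|f_{c}|$ is large. If some point within distance $(\log v)^{-2}$ has $|f_{c}|\geq2v$, move to it, and repeat. The total distance covered is at most 1, so the process stops. We reach a point $z$ with a value $v$ at least as large, such that $|f_{c}|\leq2v$ within distance $(\log v)^{-2}$. By Cauchy's estimate, $|f_{c}| \geq v/2$ within a distance $\epsilon\asymp(\log v)^{-2}$ of $z$.

The cusps spanned by integral vectors with coordinates $O(\epsilon^{-2})$ come within any fixed multiple of $\epsilon$ of every point of the product of the boundary spheres. Choose such a cusp $c'$ near the antipode of $c$ with respect to $z$, so that the leaf joining $c$ and $c'$ passes within $\epsilon$ of $z$. The remark and Step 2, with $Y \ll \epsilon^{-4}$, bound $f_{c'}$ near $z$. Hence $\log v\ll\epsilon^{-4/9}\ll(\log v)^{8/9}$. So $v$ is bounded, as claimed.

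\emph{Step 4: invariance.} The $f_{c}$ are now uniformly Lipschitz on compact sets. Let $c$ and $c'$ be at distance $\epsilon$, and choose $c''$ close to the antipode of $c$ with respect to $z$. The leaves joining $c''$ to $c$ and to $c'$ both pass within $O(\epsilon)$ of $z$, so $|f_{c}(z)-f_{c'}(z)|\ll\epsilon$. Thus $c \mapsto f_{c}$ extends to the whole product of boundary spheres.

Let $\ell$ be a product of complex geodesics through $z$. By continuity, $f_{c}(z)$ has the same value $h(z,\ell)$ for all $c$ in the product of the boundary circles of $\ell$. The section $h$ is locally Lipschitz on the complex manifold of pairs $(z,\ell)$. For each $c$, it is holomorphic on the complex submanifold on which $\ell$ ends at $c$. At every point, the tangent spaces of two such submanifolds span the whole tangent space. So $h$ satisfies the Cauchy--Riemann equations almost everywhere, and is holomorphic. It is therefore constant on the fibers $(\mathbb{P}^{1})^{d}$ over $z$. This means that $f_{c}$ is independent of $c$, so $f$ is invariant under $\UU(A)(k)$. Its constant terms vanish by construction.
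\end{proof}

\section{Non-Vanishing of the Unitary Series \label{NonVan}}

We adapt an argument of Nekov\'{a}\v{r} and Schappacher \cite{NS} for Heegner points. By \cite{Ka} and \cite{Sh1}, we can choose $\Gamma$ with $\Alb(X^{\tor})\neq0$. The variety $X$ and all of its special points are defined over the abelian extension $E'$ of $E$ with Galois group $\UU(1)(k)\backslash\UU(1)(\A_{f})$.

At a prime of $k$ that is inert in $E$, a uniformizer from $k$ maps to 1 in this group. So the residue fields of $E'$ above it are finite. Reducing at two such primes of good reduction and different residue characteristics, we see that the torsion subgroup of $\Alb(X^{\tor})(E')$ is finite.

The special points are Zariski dense, so their Albanese image is infinite. Hence some difference of special points has infinite order. Decomposing it under $\UU(1)$ as in Section \ref{conclusion}, we get $M_{K}\neq0$ for some $K$. By \eqref{coef}, some $Z_{\lambda}(\varphi)$ is then non-zero. By linearity and translation, we may assume that $\lambda$ is supported on the identity component and that $\varphi$ is the characteristic function of a coset in $(L^{*}/L)^{n}$, for some lattice $L$. Thus $F^{\circ}\neq0$ for this lattice and a sufficiently small $\Gamma$.

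\end{document}
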